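\documentclass[11pt]{amsart}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}
\usepackage{amssymb}

\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\ov{\overline}
\def\a{\alpha}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\Si{\Sigma}
\def\vt{\vartheta}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Fill}{fill}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Homoclinic orbits without genericity]
{Homoclinic orbits for geodesic flows of surfaces and Reeb flows,
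without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any smooth riemannian metric on a closed surface, we show that a
stable and an unstable separatrix of a hyperbolic closed geodesic cross,
unless one of them is a connection or accumulates on a degenerate closed
geodesic of the same length. The same holds for Reeb flows on closed
3-manifolds, where we give a necessary and sufficient condition for
crossing.
\end{abstract}

\maketitle
\parskip +4pt
\tableofcontents

\section{Introduction.}

Consider the geodesic flow of a $C^\infty$ riemannian metric on a closed
surface, and a hyperbolic closed orbit $\ga$. Removing $\ga$ from
$W^s(\ga)$ and $W^u(\ga)$ leaves immersed cylinders, the
{\it separatrices} of $\ga$. There are two stable and two unstable ones if
the Floquet multipliers are positive, and one of each kind if they are
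negative. Let $T(\ga)$ be the minimal period in the first case and twice
the minimal period in the second.

On a small disk transversal to $\ga$ the local invariant manifolds bound
four open quadrants, the {\it sectors} of $\ga$. A separatrix is
{\it adjacent} to a sector if it contains one of its sides. It
{\it accumulates on} the sector if it meets it arbitrarily near $\ga$. A
stable and an unstable separatrix of $\ga$ always have a common adjacent
sector.

Two separatrices {\it cross} if there is an embedded rectangle, transversal
to the flow, in which the first contains an arc joining the left side to
the right side, the second contains an arc joining the bottom to the top,
and each arc avoids the other two sides. A crossing of two separatrices of
$\ga$ is a topologically transversal homoclinic intersection, and it forces
positive entropy \cite{BW}.

A {\it connection} is an unstable separatrix of a hyperbolic orbit which is
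also a stable separatrix of a hyperbolic orbit. We call a closed orbit
$\eta$ a {\it companion} of $\ga$ if $T(\ga)$ is a period of $\eta$, not
necessarily minimal, and the two orbits are freely homotopic when both are
run for time $T(\ga)$. The companion is {\it degenerate} if $1$ is a
Floquet multiplier for this period. By Stokes' theorem the two ends of a
connection are companions.

Contreras and Oliveira \cite[Thm.~A]{CO} found homoclinics in all the
separatrices when the metric is {\it Kupka-Smale}, that is, when all closed
orbits and their iterates are nondegenerate and all stable and unstable
manifolds meet transversally. We remove this hypothesis.

\begin{MainThm}\label{TA}\quad

Let $\cL^u$, $\cL^s$ be an unstable and a stable separatrix of a hyperbolic
closed orbit $\ga$ of the geodesic flow of any closed riemannian surface.
Then $\cL^u$ and $\cL^s$ cross and have the same closure, unless one of
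them is a connection or has a degenerate companion of $\ga$ in its closure.
\end{MainThm}

Neither exception can be omitted. Take a torus of revolution
$dr^2+a(r)^2d\vt^2$, $r\in\re/2\Z$, where $a$ attains its minimum exactly
at $r=0$ and $r=1$, and $a''(0)>0$. The parallel $r=0$ is hyperbolic. By
Clairaut's integral its separatrices tend to the parallel $r=1$, so it has
no homoclinics. They are connections if $a''(1)>0$, and the second parallel
is a degenerate companion if $a''(1)=0$.

For generic area preserving maps, homoclinic points for all saddles were
obtained by Pixton \cite{Pi} on the sphere, by Oliveira \cite{Ol} on the
torus, and by Le Calvez and Sambarino \cite{LS} in every genus. Xia and
Zhang \cite{XZ} treated generic spheres of positive curvature. For
Kupka-Smale Reeb flows, \cite[Thm.~B]{CO} requires surfaces of section of
genus at most one. Colin, Hryniewicz and Rechtman \cite{CHR} removed the
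restriction on the genus. In addition to the Kupka-Smale condition they
assume that the closed orbits are equidistributed, and also a condition on
elliptic orbits which, as they remark, can be dropped using \cite{OC1}. All
these theorems impose conditions on the closed orbits of all periods.

Let $(N,\la)$ be a closed connected $C^\infty$ contact 3-manifold with Reeb
flow $\psi_t$. Geodesic flows are the case of the Liouville form on a unit
tangent bundle. A {\it Birkhoff section} is an immersed compact connected
surface $\Si$ which meets every orbit segment of some fixed length, whose
boundary covers finitely many closed orbits, and whose interior is embedded
in their complement and transversal to the flow. Theorem~\ref{TA} is a
special case of the following.

\begin{MainThm}\label{TB}\quad

Suppose that $(N,\la)$ has a Birkhoff section, and let $\ga$ be a
hyperbolic closed orbit.
\begin{enumerate}
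\item\label{B1} Let $\cL^u$, $\cL^s$ be the separatrices adjacent to a
sector $Q$ of $\ga$. They cross if and only if both accumulate on $Q$. In
that case they have the same closure.
\item\label{B2} A separatrix of $\ga$ which fails to accumulate on one of
its adjacent sectors is a connection or has a degenerate companion of $\ga$
in its closure.
\end{enumerate}
\end{MainThm}

The hypothesis is always satisfied. Birkhoff sections exist for Kupka-Smale
Reeb flows by Contreras and Mazzucchelli \cite[Thm.~A]{CM}, for all
geodesic flows of closed orientable surfaces by Alves and Mazzucchelli
\cite[Thm.~D]{AM}, and for all Reeb flows on closed 3-manifolds by the
recent preprint \cite{Bir}. We rely on \cite{Bir} only for the flows not
covered by \cite{CM} or \cite{AM}.

\begin{Corollary}\label{C1}\quad

Let $\ga$ be a hyperbolic orbit of a Reeb flow on a closed 3-manifold, with
no degenerate companions. A stable and an unstable separatrix of $\ga$
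cross if and only if neither is a connection. In particular, in a
Kupka-Smale Reeb flow every hyperbolic orbit has transversal homoclinics in
all its separatrices.
\end{Corollary}

\begin{Corollary}\label{C2}\quad

Let $\ga$ be a hyperbolic orbit of a Reeb flow on a closed 3-manifold. If
$\ga$ has no companion other than itself, for example if $T(\ga)$ is not a
period of any other orbit, then all the separatrices of $\ga$ contain
homoclinic orbits.
\end{Corollary}

Item~\eqref{B2} refines theorems of Cartwright and Littlewood \cite{CL},
Mather \cite{Ma1}, and Oliveira and Contreras \cite{OC1} on fixed prime
ends. We follow their method and keep track of the action.

The main work is in item~\eqref{B1}. It fails for general area preserving
maps, as the time one map of a quasi-minimal flow in genus two shows. The
proofs in \cite{LS}, \cite{CHR} count periodic points with the Lefschetz
formula, which requires control of all of them. We argue differently. If
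there is no crossing, the passage near $\ga$ forces both separatrices to
run parallel to one of them. Brouwer's lemma then produces a disk of
positive area whose boundary has almost zero action. Nielsen-Thurston
theory, which is also used in \cite{LS}, takes care of the mapping class of
the return map.

In section~\ref{sB} we prove theorem~\ref{TB} and its corollaries from two
results on surfaces. The first describes the return map at a hyperbolic
boundary orbit and is proved in section~\ref{sbd}. The second,
theorem~\ref{TC}, is proved in section~\ref{sC}.

\section{Proof of Theorem B.}\label{sB}

\subsection{Exact maps and their saddles.}\quad

Let $\ov S$ be a closed connected oriented surface, $P\subset\ov S$ a
finite set and $S=\ov S\setminus P$. Let $\la$ be a smooth 1-form on $S$
such that $d\la$ is an area form of finite total area. A homeomorphism $f$
of $\ov S$ is {\it exact} if it restricts to a diffeomorphism of $S$ with
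$f^*\la-\la=d\tau$ for some function $\tau$. The powers of $f$ are exact,
and we may add periodic orbits to $P$.

The {\it action} of a piecewise $C^1$ path $a$ from $z$ to $f(z)$ is
$\cA(a)=\tau(z)-\int_a\la$. If $a$, $b$ are two such paths and $\a$ joins
the origin of $a$ to the origin of $b$, then
\begin{equation}\label{act}
\int_{\a\cdot b\cdot f(\a)^{-1}\cdot a^{-1}}\la=\cA(a)-\cA(b).
\end{equation}
Thus for a curve with $f(\ell(t))=\ell(t+1)$ the action of $\ell[t,t+1]$
does not depend on $t$. We denote it by $\cA(\ell)$.

A fixed point $p\in\ov S$ is a {\it saddle} if a neighborhood of $p$ is the
union of an even number of closed sectors, arranged cyclically, with
consecutive ones sharing a side. We require each sector to have coordinates
$(x,y)\in[0,1]^2$, of class $C^1$ outside $p=(0,0)$, in which
$$
f(x,y)=(\mu x,\,y/\mu)\quad\text{for }x\le1/\mu,\qquad \mu>1.
$$
The {\it unstable branch} adjacent to a sector $Q$ is the injective curve
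$L:\re\to S$ given by $L(t)=(\mu^t,0)$ for $t\le0$ and $f(L(t))=L(t+1)$.
Its {\it collar} is the map $\Phi:\re\times[0,1/\mu]\to S$ given by
$$
\Phi(t,h)=(\mu^t,h\mu^{-t})\quad\text{for }-1\le t\le0,
\qquad f(\Phi(t,h))=\Phi(t+1,h).
$$
Using the next sector we extend $\Phi$ to small negative $h$, as a local
homeomorphism with the same equivariance. Stable branches and their collars
are defined with $f^{-1}$. Paths in a branch are understood to be
continuous in the parameter of the branch.

\begin{Definition}
A branch $B$ {\it follows $L$ through $Q$} if for every large $n$ there is
an arc in $[-n,n]\times\,]0,1/n]$, joining the two vertical sides, whose
image under $\Phi$ is a path in $B$. We call these paths {\it strands} of
$B$.
\end{Definition}

\begin{MainThm}\label{TC}\quad

Let $L$ be an unstable branch of a saddle of an exact map, adjacent to a
sector $Q$. If $L$ follows itself through $Q$, then no stable branch of a
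saddle follows $L$ through $Q$.
\end{MainThm}

Now let $\Si$ be a Birkhoff section and $S$ its interior. Collapse each
boundary circle to a point to obtain $\ov S$. The first return map $f_0$
extends to $\ov S$. It is exact, with $\tau$ the return time, which is
bounded. A point of $\ov S$ {\it represents} a closed orbit $\eta$ if it
lies in $\eta\cap S$ or comes from a boundary circle covering $\eta$.

\begin{Proposition}\label{Psad}\quad

If $q\in\ov S$ represents a hyperbolic orbit $\eta$, then $q$ is a saddle
of $f_0^k$ for some $k\ge1$. Flowing for a bounded time carries each sector
of $\eta$ to a sector of $q$, and conjugates the local return map after
time $T(\eta)$ to $f_0^k$.
\end{Proposition}

For the rest of this section $p$ represents $\ga$, $T=T(\ga)$, and
$f=f_0^k$ is given by this proposition. If a branch $L$ of $p$ lies in the
separatrix $\cL$, then $\cL\cap S=\bigcup_{i=0}^{k-1}f_0^i(L)$. Also
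$\cA(L)=T$. Indeed, $\cA(L)$ is the integral of $\la$ over a loop which is
homotopic in $\cL\cup\ga$ to $\ga$ run for time $T$, and $d\la$ vanishes on
$\cL$.

\subsection{Separatrices which accumulate on a sector.}
Proof of item~\eqref{B1}.

\begin{Lemma}\label{Ldich}\quad

Let $L^u$, $L^s$ be the branches adjacent to a sector $Q$. If two branches
accumulate on $Q$ and do not cross, then both follow $L^u$ through $Q$ or
both follow $L^s$ through $Q$.
\end{Lemma}

\begin{proof}
On the open sector put $u=\log_\mu x$, $v=\log_\mu y$ and $w=u+v$. Then
$f(u,v)=(u+1,v-1)$, and the point $(u,v)$ is $\Phi(u,\mu^w)$.

Suppose that $B$ accumulates on $Q$ and does not follow $L^u$. Then for
every large $M$, $u$ varies by less than $M$ on each arc of $B$ contained
in $\{w\le-3M\}$. There are points of $B$ with $w$ arbitrarily negative,
and after iteration they satisfy $-M-1\le u\le-M$. Travel along $B$ from
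such a point towards the saddle of $B$. While $-\infty<w\le-3M$ we have
$-2M-1<u<0$ and $v<0$. So we remain in the chart, away from all fixed
points. Therefore we reach $w=-3M$, or else $w\to-\infty$.

In either case there is $w_0\le -3M$ such that each compact interval below
$w_0$ is the range of $w$ on some arc of $B$. Since $u$ varies by less than
$M$ on these arcs, $B$ follows $L^s$. Moreover, for $c$ sufficiently
negative, take the arc corresponding to $[2c-5M,2c+5M]$ and iterate it
until $|u-c|\le M$ along it. It then traverses the square
$|u-c|,|v-c|\le3M$ from bottom to top.

If the other branch did not follow $L^s$, the symmetric argument would give
an arc of it which traverses the same square from left to right inside
$|v-c|\le M$. The two branches would cross.
\end{proof}

Suppose that $\cL^u$ and $\cL^s$ accumulate on $Q$ and do not cross. Then
some $B^u=f_0^i(L^u)$ and $B^s=f_0^j(L^s)$ accumulate on $Q$. By
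lemma~\ref{Ldich}, reversing time if necessary, both follow $L^u$
through~$Q$.

A branch which follows $B^u$ through some sector also follows $L^u$ through
$Q$, because its strands approximate every compact arc of $B^u$. By
induction $f_0^{ni}(L^u)$ follows $L^u$ through $Q$ for all $n\ge1$. Taking
$n=k$ we see that $L^u$ follows itself. This contradicts theorem~\ref{TC}.

Conversely, suppose that the separatrices cross. Then $\cL^u$ accumulates
from both sides on a compact arc of $\cL^s$ inside the rectangle. Flowing
forward we see that $\cL^u$ accumulates on $Q$, and the same holds for
$\cL^s$ by symmetry. Finally, Mather's accumulation lemma
\cite[Cor.~8.3]{Ma1}, \cite[Thm.~4.3]{OC2} says that a branch of an area
preserving homeomorphism which meets a compact connected invariant set is
contained in it. Hence two branches which intersect have the same closure,
and $\ov{\cL^u}=\ov{\cL^s}$. \qed

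\subsection{Separatrices which miss a sector.}
Proof of item~\eqref{B2}.

We may assume that the separatrix $\cL$ is unstable. Let $L\subset\cL$ be
the branch adjacent to the sector which is missed, and let $K$ be its
closure in $\ov S$. For small $\e$ the set $\Phi(\re\times\,]0,\e[)$ is
disjoint from $K$. It lies in an invariant component $U$ of
$\ov S\setminus K$.

We use the prime ends compactification $\widehat U$, see \cite{Ma1},
\cite{Ma2} or \cite[\S2]{OC1}. It is a compact surface with boundary to
which $f$ extends. Each $e\in\partial\widehat U$ has a basis of half disk
neighborhoods $V_1\supset V_2\supset\cdots$, cut off by cross-cuts $\si_n$
which have disjoint closures and converge in $\ov S$ to a point $q\in K$.

The collar identifies $L$ with an open arc of $\partial\widehat U$. Let
$e=\lim_{t\to+\infty}L(t)$ in $\widehat U$. This is a fixed prime end. Fix
$V_n$, $\si_n$, $q$ as above, so that $V_1\cap U$ misses $P$ and one side
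of $e$ in $V_1\cap\partial\widehat U$ lies in $L$. Note that
$\area(V_n\cap U)\to0$. Below, $C\subset S$ is a piecewise $C^1$ Jordan
curve bounding a small disk around $q$, and limits are taken as this disk
shrinks to $q$.

\begin{Lemma}\label{Lcut}\quad

There is a component $\si$ of $C\cap U$ which starts at a point $L(t)$ and
cuts off a half disk neighborhood $V$ of $e$, with $t\to+\infty$ and $V$
shrinking to $e$. For each $j\ge1$ we have
$\si\cap f^j(\si)\ne\emptyset$ when $C$ is small enough.
\end{Lemma}

\begin{proof}
Given $n$, a small $C$ has $\si_n$ outside it and some $\si_m$, $m>n$,
inside it. The region of $U$ between these two cross-cuts is a disk, so one
component $\si$ of $C\cap U$ separates them in it. This gives the first
assertion. For small $C$ both $V$ and $f^j(V)$ lie in $V_1$. If their
cross-cuts were disjoint, one half disk would strictly contain the other
and would have larger area.
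\end{proof}

In particular $f(q)=q$, and $q$ represents a closed orbit
$\eta\subset\ov\cL$. Take the shortest initial segment of $\si$ which
contains a pair of points $z$, $f(z)$. Let $a\subset\si$ be the arc from
$z$ to $f(z)$. By minimality, the arcs of $\si$ and $f(\si)$ which go from
$L$ to $f(z)$ form a Jordan curve with $L[t,t+1]$. It bounds a disk
$\Delta\subset U$ which shrinks to $e$. By \eqref{act},
\begin{equation}\label{tri}
\cA(L)-\cA(a)=\pm\area(\Delta)\longrightarrow0,
\end{equation}
where the sign is that of the orientation of this Jordan curve.

\begin{Lemma}\label{Lcomp}\quad

The orbit $\eta$ is a companion of $\ga$, and it is degenerate or
hyperbolic.
\end{Lemma}

\begin{proof}
Take for $C$ round circles in a chart if $q\in S$, and curves parallel to
$\partial\Si$ if $q\in P$. Let $b$ be the loop in $N$ formed by the orbit
segment from $z$ to $f(z)$ and by $a^{-1}$. It has bounded length and lies
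in a shrinking tube around $\eta$. Hence its degree $m$ over $\eta$ is
bounded, and $\int_b\la-m\int_\eta\la\to0$. But $\int_b\la=\cA(a)\to T$ by
\eqref{tri}. So $T=m\int_\eta\la$ for small $C$. The disk $\Delta$ and the
flow give a free homotopy from $b$ to the loop in $\cL$ which defines
$\cA(L)$. Thus $\eta$ is a companion.

If $q=p$ there is nothing more to prove. Otherwise pass to the universal
cover of $S\setminus\{p,q\}$, and let $F$ be the lift of $f$ which
preserves a lift of $L$. Lift $\si$ to an arc $\tilde\si$ starting on it.
Since $V_1$ is simply connected, lemma~\ref{Lcut} gives
$\tilde\si\cap F^j(\tilde\si)\ne\emptyset$. The arc $\tilde\si$ lies in a
component $E$ of the preimage of a fixed punctured disk around $q$. Since
there are at least two punctures, $E$ is the universal cover of this
punctured disk. The case $j=1$ shows that $F$ preserves $E$ near $q$.

On the universal cover of a tube around $\eta$ with $\eta$ removed, take
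coordinates $(s,r,\vt)$, where $s$ is the time along $\eta$ and $(r,\vt)$
are polar coordinates. We can regard $E$ as a surface in this cover. There
$F(z)=d^{-1}(\psi_{\tau(z)}(z))$, where
$$
d(s,r,\vt)=(s+T,\,r,\,\vt+2\pi n)
$$
is the deck transformation defined by $b$. The variations of $s$ and $\vt$
along $C$ are bounded by a constant $c_0$. So $n$ is bounded, and we may
assume that it is constant along a sequence of curves $C$.

Since $\tilde\si$ meets $F^j(\tilde\si)$, there is an orbit segment on
which $s$ increases by $jT$ and $\vt$ by $2\pi jn$, with errors at most
$c_0$. Letting $C$ shrink, we get for every $j$ a solution of the
linearized flow with the same property. Hence the action of $d\psi_T$ on
the circle of directions normal to $\eta$ has integer rotation number, and
so it has a fixed point. The multipliers are therefore positive. As their
product is $1$, the lemma follows.
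\end{proof}

The next lemma finishes the proof of item~\eqref{B2}.

\begin{Lemma}\quad

If $\eta$ is hyperbolic, then $L$ is a stable branch of $q$.
\end{Lemma}

\begin{proof}
Replace $f$ by a power for which $q$ is also a saddle. This does not change
$U$, $e$ or $q$. We construct special curves $C$. Choose a point near $q$
on each local branch of $q$. In a given sector let these be $(x_0,0)$ and
$(0,y_0)$. Choose a {\it vertex} $(x_1,y_1)$ with $0<x_1<x_0$ and
$0<y_1<y_0$, and choose it in $K$ if $K$ accumulates on this sector. Let
$x(h)$, $y(h)$ be the affine functions on $[0,x_1y_1]$ going from $x_0$ to
$x_1$ and from $y_0$ to $y_1$. The part of $C$ in the sector consists of
the arcs
$$
h\mapsto(h/y(h),\,y(h))\qquad\text{and}\qquad h\mapsto(x(h),\,h/x(h)),
$$
which meet only at the vertex.

The map $f$ preserves $xy$. So a pair $z,f(z)\in C$ has one point on each
of the two arcs of a single sector, at a parameter with $x(h)y(h)=\mu h$.
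Every sector contains such a pair. By the minimality in its definition, the
arc $a$ stays in one sector and passes through its vertex. This vertex is
then in $U$. Hence the open sector is disjoint from $K$ near $q$.

Since $\si$ starts in $K$, it enters this open sector at one of the chosen
points $z'$, lying on a branch $L'$ of $q$. The arcs of $\si$ and $f(\si)$
from $z'$ and $f(z')$ to $f(z)$, together with an arc of $L'$, bound a
small disk $\Delta'$ in the open sector. As in \eqref{tri},
$$
\cA(L')-\cA(a)=\pm\area(\Delta')\longrightarrow0.
$$
There are finitely many possibilities for $L'$, so $\cA(L)=\cA(L')$ for
small $C$. Then $\Delta$ and $\Delta'$ have the same signed area. In
particular they lie on the same side of their common boundary arcs. The
rest of $\partial\Delta$ does not enter the open sector near $q$, so
$\Delta'\subset\Delta$. Equality of the areas gives $\Delta'=\Delta$. Thus
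$L[t,t+1]\subset K\cap\partial\Delta'$ lies in the local branch $L'$, and
$L=L'$.

If $L'$ were unstable, the backward orbit of $L(t)$ would stay arbitrarily
near $q$. This is impossible because it meets $L[0,1]$.
\end{proof}

\subsection{Proof of theorem A and the corollaries.}\quad

Outside the two exceptions, item~\eqref{B2} shows that both separatrices
accumulate on a common adjacent sector, and item~\eqref{B1} applies. This
proves theorem~\ref{TA}. It also proves corollary~\ref{C1}, because a
connection crosses no separatrix and Kupka-Smale flows have no connections.

In corollary~\ref{C2} every connection of $\ga$ is homoclinic, so the
connections pair stable separatrices with unstable ones. If a separatrix is
not a connection, there is then one of the opposite type which is not a
connection either, and the two cross. \qed

\section{The return map at a hyperbolic boundary orbit.}\label{sbd}

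Here we prove proposition~\ref{Psad}. A hyperbolic fixed point of a smooth
surface map is $C^1$ linearizable \cite{Har}, which settles the case
$q\in S$. Let $q\in P$. A similar description is given in \cite[\S3]{CO}
under a transversality condition at $\partial\Si$, which we do not assume.

Take coordinates $(s,r,\vt)$, $0<r<r_0$, on the universal cover of a
punctured tube around $\eta$, as in lemma~\ref{Lcomp}. Choose them so that
the local separatrices are $\vt\in\frac\pi2\Z$ and the deck transformations
are translations of $(s,\vt)$. These change $\vt$ by multiples of $\pi$,
and one of them is $d(s,r,\vt)=(s+T(\eta),r,\vt)$.

Let $E$ be a lift of the end of $S$ at $q$. Since $\Si$ is immersed up to
its boundary, for small $r_0$ we can parametrize $E$ as
$(s(u,r),r,\vt(u,r))$, $u\in\re$, with $s$ and $\vt$ continuous up to
$r=0$. The surface $E$ is periodic under a nontrivial translation
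$(s_E,\vt_E)$. It separates the cover and is transversal to the flow. So an
orbit segment in the cover meets it at most once.

We claim that $\vt_E\ne0$. Otherwise the same holds for all the ends of $S$
at $\eta$, because they are disjoint. Then $\vt$ is bounded on each of
their lifts, and only finitely many lifts meet a given stable separatrix
$\{\vt=\text{const}\}$. A forward orbit in this separatrix would meet $\Si$
finitely many times, which is impossible for a Birkhoff section.

Consequently $s$ is bounded on the part of $E$ in a wedge
$i\frac\pi2\le\vt\le(i+1)\frac\pi2$, and $E$ separates the two ends
$s\to\pm\infty$ of the wedge. Near $r=0$, flowing for a bounded time is
therefore a diffeomorphism from the quadrant $\{s=0\}$ of the wedge onto
this part of $E$. The wedges thus divide a neighborhood of $q$ into
$2|\vt_E|/\pi$ sectors, which inherit the linearizing coordinates of the
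quadrants.

An orbit near $\eta$ meets $d(E)$ after $E$. Let $k\ge1$ be the number of
its returns to $S$ in going from $E$ to $d(E)$. By transversality $k$ is
locally constant, so it is the same for all the sectors. By construction
$f_0^k$ corresponds to the local return map after time $T(\eta)$. \qed

\section{Branches of exact maps.}\label{sC}

In this section we prove theorem~\ref{TC}. We assume throughout, for a
contradiction, that both $L$ and a stable branch follow $L$ through $Q$.
Their strands are called {\it unstable} and {\it stable strands}. The
assumption is inherited by the positive powers of $f$, and so are the
lemmas below. We add the saddles of the two branches to $P$.

\subsection{Invariant lifts and free arcs.}\quad

A {\it model} is a plane $\Pi$ with a local diffeomorphism $\pi:\Pi\to S$
and a homeomorphism $F$ of $\Pi$ such that $\pi\circ F=f\circ\pi$. We pull
back $\la$ and $\tau$, so that \eqref{act} holds in $\Pi$. A set
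$X\subset\Pi$ is {\it free} if $F(X)\cap X=\emptyset$.

An {\it invariant lift} is a lift $L_1:\re\to\Pi$ of $L$ with
$F(L_1(t))=L_1(t+1)$. For small $|h|$ the collar lifts to an equivariant
map $\Phi_1$ with $\Phi_1(t,0)=L_1(t)$, and the strands lift with it. By
uniqueness of lifts, distinct invariant lifts are disjoint, and a lifted
unstable strand which meets an invariant lift is contained in it. Since the
saddles are punctures, a lifted compact arc of the stable branch leaves
every compact set under $F^n$ as $n\to+\infty$. The same holds for arcs of
$L$ as $n\to-\infty$.

We use Brouwer's lemma in the following form, see \cite[Prop.~1.3]{Fr}.
{\it If an orientation preserving homeomorphism of the plane has no fixed
points, then every free arc or closed disk is disjoint from all its other
iterates.} In particular every orbit leaves every compact set, in both
directions of time.

\begin{Lemma}\label{Linj}\quad

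If $F$ has no fixed points, then $\Phi_1$ is injective on
$\re\times[-\e,\e]$ for small $\e$.
\end{Lemma}

\begin{proof}
Choose $\e$ so that $\Phi_1$ is injective on $[-2,3]\times[-\e,\e]$.
Suppose that $\Phi_1(t,h)=\Phi_1(t',h')$, and take $n\in\Z$ with
$|t'-n-t|\le\frac12$. The image of the segment from $(t,h)$ to $(t'-n,h')$
is free and meets its $n$-th iterate. So $n=0$, and then $(t,h)=(t',h')$.
\end{proof}

The next lemma is the only place in this section where exactness is used.

\begin{Lemma}\label{Lbr}\quad

If $F$ has no fixed points, then no free arc meets two distinct invariant
lifts.
\end{Lemma}

\begin{proof}
Otherwise there is a free closed disk $D$ whose interior $D^\circ$ meets
two distinct invariant lifts $L_1$, $L_2$. Take $\e$ from lemma~\ref{Linj}
for both.

{\it Step 1. After exchanging the lifts if necessary, there is a point
$L_2(s)\in D^\circ$ which is not in $\ov{L_1}$.}
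Suppose not. Then a point of $L_1\cap D^\circ$ is a limit of points of
$L_2\cap D^\circ$. These lie in $\ov{L_1}$ and also in the open set
$\Phi_1(\{0<|h|<\e\})$. But this open set is disjoint from $L_1$.

{\it Step 2. For small $\delta>0$, $L_1$ is disjoint from
$\Phi_2(\re\times[0,\delta])$.}
Otherwise $L_1$ contains points $\Phi_2(t,h)$ with $0\le t\le1$ and $h>0$
arbitrarily small. Given $n$, choose one below the $n$-th unstable strand.
The curve $L_1$ must leave the rectangle $\Phi_2([-n,n]\times[0,1/n])$, and
it cannot meet $L_2$. So it reaches a vertical side, or else it meets the
strand and contains it. In both cases $L_1$ contains an arc of the
rectangle on which $t$ varies by at least $n-1$. By invariance it contains
a point $\Phi_2(s,h)$ with $0<h\le1/n$. This contradicts step~1.

Fix a small box $Z=\Phi_2([s-\rho,s+\rho]\times[-\rho,\rho])$ contained in
$D^\circ\setminus\ov{L_1}$. Choose $t_1$, $t_2$ and $\e'\le\e$ with
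$\Phi_i(\{t_i\}\times[0,\e'])\subset D^\circ\setminus Z$. Fix one stable
and one unstable strand over both intervals $[t_i,t_i+1]$, of height less
than $\e'$. Take $\delta<\rho/2$ as in step~2 and smaller than their
minimal heights. Put
$$
W_i=\Phi_i([t_i,t_i+1]\times[0,\delta]),\qquad
a_i^h=\Phi_i([t_i,t_i+1]\times\{h\}).
$$

{\it Step 3. Returns of these sets.}
Write $X\dashv Y$ if $F^n(X)\cap Y=\emptyset$ for all large $n>0$. For a
compact set $X$, let $\Fill(X)$ be its union with the bounded components of
its complement. If $Y$ is compact and connected, then
$$
X\dashv Y\ \Longrightarrow\ \Fill(X)\dashv Y,
\qquad
Y\dashv X\ \Longrightarrow\ Y\dashv\Fill(X).
$$
Indeed, the relevant iterates of $Y$ are connected, miss $X$, and contain a
point outside $\Fill(X)$, because orbits go to infinity.

The set $W_i$ lies in the filling of the union of $D$, $F(D)$, $a_i^0$ and
one strand, which can be taken stable or unstable. For $0<h\le\delta$, the
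arc $a_i^h$ lies in the filling of the union of $D$, $F(D)$ and two stable
strands, one above it and one below it. Also $D\dashv D$ by Brouwer's
lemma. For every compact connected $Y$ we obtain
\begin{align}
&D\dashv W_i,\label{r1}\\
&D\dashv Y\ \Longrightarrow\ a_i^h\dashv Y
   \qquad(0<h\le\delta),\label{r2}\\
&D\dashv Y\ \text{ and }\ Y\cap L_1=\emptyset
   \ \Longrightarrow\ W_1\dashv Y.\label{r3}
\end{align}

Fix $0<h\le\delta$ and let $Y$ be $Z$ or $a_2^h$. Then $D\dashv Y$ and
$Y\cap L_1=\emptyset$, so $W_1\dashv Y$ by \eqref{r3}. Also $Y\dashv W_1$
by \eqref{r1} and \eqref{r2}. So only finitely many iterates of $W_1$ meet
$Y$, and no iterate of $a_1^0$ does. Hence for all sufficiently small
$h'>0$ the line $\ell_1=\Phi_1(\re\times\{h'\})$ is disjoint from $Z$ and
from the line $\ell_2=\Phi_2(\re\times\{h\})$. By \eqref{r1} and
\eqref{r2}, each $\ell_i$ meets $D$ in a compact set of parameters.

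{\it Step 4. The area.}
Take a smooth arc $\a\subset D^\circ\setminus Z$ from $\ell_1$ to $\ell_2$
which meets these lines only at its endpoints. The arcs $\a$, $F(\a)$ and
one fundamental arc of each line form a Jordan curve. By \eqref{act} it
encloses area $|\cA(\ell_1)-\cA(\ell_2)|$. This tends to $0$ as
$h,h'\to0$, because both actions tend to $\cA(L)$.

All the iterates of $Z$ miss $\ell_1$, and by Brouwer's lemma they miss
$\a$ and $F(\a)$. Therefore some $F^n(Z)$ meets the Jordan curve exactly in
its horizontal segment at height $h$. One of the two parts into which this
segment divides $F^n(Z)$ is enclosed by the curve. Since $0<h<\rho/2$, the
areas of both parts have a positive lower bound independent of $h$ and
$h'$. This is a contradiction.
\end{proof}

We remove the fixed points with a tower of coverings, as in
Papakyriakopoulos' proof of Dehn's lemma \cite{Pa}.

\begin{Lemma}\label{Lfree}\quad

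In any model, no free arc meets two distinct invariant lifts.
\end{Lemma}

\begin{proof}
Suppose that a free arc $\a$ joins $L_1(t_1)$ to $L_2(t_2)$. After
perturbing $\a$, the loop
$$
R=\a\cdot L_2[t_2,t_2+1]\cdot F(\a)^{-1}\cdot L_1[t_1,t_1+1]^{-1}
$$
has finitely many double points. Choose the model, the lifts and $\a$ so
that their number is minimal. There are no fixed points on $R$.

Suppose first that $\Fill(R)$ contains no fixed points. Then $R$ is
contractible in its component of $\Pi\setminus\Fix F$. This component is
invariant and contains $L_1$ and $L_2$. Lift $\a$, $L_1$, $L_2$ to its
universal cover, keeping them attached, and take the lift of $F$ which
preserves the lift of $L_1$. Since $R$ lifts to a loop, it also preserves
the lift of $L_2$. This model has no fixed points, which contradicts
lemma~\ref{Lbr}.

So there is a fixed point $q$ in a bounded component of $\Pi\setminus R$.
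Make the same construction in the universal cover of $\Pi\setminus\{q\}$.
The lift $F'$ commutes with the deck group, so it preserves all the lifts
of $L_1$. The curves $L_i(]-\infty,1])$ are disjoint properly embedded rays
in $\Pi$. Near infinity their lifts alternate, and $F'$ preserves their
order because it preserves orientation. Hence $F'$ also preserves each lift
of $L_2$, and $R$ lifts to a loop $R'$.

The image of $R$ contains a loop which winds around $q$, and this loop does
not lift. So the projection is not injective on the image of $R'$. Thus
$R'$ has fewer double points than $R$, contrary to minimality.
\end{proof}

\begin{Lemma}\label{Lself}\quad

In any model, an invariant lift $L_1$ is disjoint from
$\Phi_1(\re\times\,]0,\e])$ for small $\e$.
\end{Lemma}

\begin{proof}
Suppose that $L_1(t')=\Phi_1(t,h)$ with $h>0$ small. The free arc
$\a=\Phi_1(\{t\}\times[0,h])$ and the arc of $L_1$ between $t$ and $t'$
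form a loop. Apply lemma~\ref{Linj} to the universal cover of the component
of $\Pi\setminus\Fix F$ containing $L_1$. It shows that this loop is not
contractible in $\Pi\setminus\Fix F$.

Perturb $\a$ so that it meets that arc of $L_1$ finitely many times. The
loop then decomposes into Jordan curves, each made of an arc of $L_1$ and
an arc $\beta\subset\a$. One of them surrounds a fixed point $q$. In the
universal cover of $\Pi\setminus\{q\}$ one lift of $F$ preserves all the
lifts of $L_1$, and a lift of $\beta$ is a free arc joining two of them.
This contradicts lemma~\ref{Lfree}.
\end{proof}

\subsection{The universal cover.}\quad

We now take as model the universal cover of $S$, with deck group $G$. Fix a
lift $L_0$ of $L$, and the lift $F$ of $f$ for which $L_0$ is invariant.
Let
$$
\theta(g)=FgF^{-1},\qquad H=\{g\in G:\theta(g)=g\},\qquad
X=\textstyle\bigcup_{g\in H}gL_0.
$$
The curves $gL_0$, $g\in H$, are distinct invariant lifts. The group $G$ is
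free of finite rank, so $H$ is finitely generated by Gersten's theorem
\cite{Ge}.

Passing to a power, we assume that $f$ fixes each puncture. If $S$ is a
plane or an annulus then $H=G$, and lemma~\ref{Lfin} below is trivial.
Until the end of its proof we assume that $\chi(S)<0$. Give $S$ a complete
hyperbolic metric of finite area. The cover is the Poincar\'e disk $\D$,
and $F$ extends to a homeomorphism of $\ov\D$.

We use the Nielsen-Thurston classification \cite{CB}, \cite{HT}. After
passing to a further power, finitely many disjoint simple closed geodesics,
the {\it reducing curves}, cut $S$ into pieces which are invariant up to
isotopy. On each piece $f$ is isotopic to the identity or is pseudo-Anosov.
A pseudo-Anosov piece carries two compact geodesic laminations. Each has a
transverse measure of full support and without atoms, which $f$ multiplies
by a factor $\kappa\ne1$. A geodesic ray in the piece which crosses no leaf
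of either lamination tends to a cusp or is asymptotic to a boundary curve.

Let $\Lambda\subset\partial\D$ be the limit set of $H$. It is the closure
of the set of fixed points of the nontrivial elements of $H$, so $F$ fixes
it pointwise. We shall use the following remark:
\begin{equation}\label{star}
g\in G\setminus\{1\},\quad g(\xi)=\xi=F(\xi)
\qquad\Longrightarrow\qquad g\in H,\quad\xi\in\Lambda.
\end{equation}
Indeed, $\theta$ preserves the cyclic stabilizer of $\xi$. It cannot invert
the generator, because $F$ fixes $\xi$ and preserves orientation. In
particular the cusp $\zeta=\lim_{t\to-\infty}L_0(t)$ lies in $\Lambda$.

\begin{Lemma}\label{Lfix}\quad

If $\xi\in\ov X\cap\partial\D$ is fixed by $F$, then $\xi\in\Lambda$.
\end{Lemma}

\begin{proof}
We may assume that $\xi\ne\zeta$. Let $\Gamma$ be the geodesic from $\zeta$
to $\xi$. We first show that $\Gamma$ crosses no leaf of the lifted
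laminations, using pseudo-distances in the manner of Handel \cite{Han}.

Fix one lamination, and let $d(x,y)$ be the measure of the set of its
leaves which separate $x$ from $y$. This is a continuous pseudo-distance.
It vanishes on each small horoball, so it extends to the cusps. The image
under $F$ of a leaf stays at a uniformly bounded distance from the leaf
with the same endpoints, and the leaves meeting a ball of given radius have
uniformly bounded measure. So there is $c>0$ with
$$
|\,d(Fx,Fy)-\kappa\,d(x,y)\,|\le c\qquad\text{for all }x,y\in\D.
$$
Put $c'=c/|\kappa-1|$. If $d(x,y)>c'$, then $d(F^nx,F^ny)\to\infty$, as
$n\to+\infty$ when $\kappa>1$ and as $n\to-\infty$ when $\kappa<1$.

Let $x$, $y$ lie on one lift of $L$. Their backward iterates eventually lie
in a common small horoball, so $d(x,y)\le c'$ if $\kappa<1$. If $\kappa>1$,
forward iteration gives this bound for any two points of a lifted stable
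strand. Such strands pass arbitrarily near both $x$ and $y$, so again
$d(x,y)\le c'$.

For $g\in H$, the leaves separating the fixed cusps $\zeta$ and $g\zeta$
form an invariant set of finite measure. Since $\kappa\ne1$, this measure
is zero. Hence $d(\zeta,x)\le c'$ for all $x\in X$. By Fatou's lemma the
set of leaves crossing $\Gamma$ has finite measure. It is invariant, so its
measure is zero. It is also open, so it is empty.

The lifts of reducing curves crossed by $\Gamma$ form a sequence with a
first term, if there are any, because $\Gamma$ starts at a cusp. The action
of $F$ on $\partial\D$ preserves this ordered sequence. So it fixes the
endpoints of each term, and these lie in $\Lambda$ by \eqref{star}. If the
sequence is infinite, the endpoints converge to $\xi$ and we are done.

Otherwise $\Gamma$ ends inside a lift of one piece, whose limit set
contains $\xi$ and is preserved by $F$. If the piece is pseudo-Anosov, then
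$\xi$ is a cusp or an endpoint of a boundary geodesic, and \eqref{star}
applies. If not, $F$ agrees on this limit set with an element $g$ of the
stabilizer of the lifted piece. When $g\ne1$, \eqref{star} applies again.
When $g=1$, the whole stabilizer lies in $H$, and $\xi\in\Lambda$.
\end{proof}

\begin{Lemma}\label{Lfin}\quad

For every compact set $D$ in the universal cover, the elements $g\in G$
such that $L_0\cap gD\ne\emptyset$ lie in finitely many cosets $Hg$.
\end{Lemma}

\begin{proof}
Since $H$ is finitely generated, $(\ov\D\setminus\Lambda)/H$ is compact
apart from finitely many cusps. These cover cusps of $S$, so they have
neighborhoods which miss the image of $GD$. It is therefore enough to show
that $\ov X\cap\partial\D\subset\Lambda$.

Suppose that $\xi\in\ov X$ lies in a component $J$ of
$\partial\D\setminus\Lambda$. Then $F(J)=J$, and some $g_J\in H$ acts on
$J$ as a nontrivial translation. If $F$ has a fixed point in $J$, its
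translates by $g_J$ give fixed points on both sides of $\xi$. Then
$F^n(\xi)$ converges to a fixed point in $J\cap\ov X$, contrary to
lemma~\ref{Lfix}.

So $F$ has no fixed points in $J$. For large $n$ the closed interval
between $\xi$ and $g_J\xi$ is then free for $F^n$, and so is a neighborhood
of it in $\ov\D$. Take $x\in X$ close to $\xi$. An arc of $\D$ in this
neighborhood joins $x$ to $g_Jx$, and these points lie on distinct
invariant lifts. This contradicts lemma~\ref{Lfree} for $f^n$.
\end{proof}

\noindent{\bf Proof of theorem~\ref{TC}:}

Lift the $n$-th unstable strand to an arc $s_n$ in the collar of $L_0$.
There is $g_n\in G$ with $g_ns_n\subset L_0$. The arcs $s_n$ accumulate on
every point of $L_0$. By lemma~\ref{Lfin}, along a subsequence we have
$g_n=h_ng$ with $h_n\in H$ and $g$ fixed.

The invariant lifts $h_n^{-1}L_0$ pass arbitrarily near $gL_0(0)$, which is
not a fixed point of $F$. By lemma~\ref{Lfree} they coincide for large $n$.
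So we may assume that $g_n=g$. Then $g\ne1$ by lemma~\ref{Lself}, and
$gL_0\subset\ov{L_0}$.

Applying $F^j$ we get $\theta^j(g)L_0\subset\ov{L_0}$ for all $j$. By
lemma~\ref{Lfin} two of the cosets $H\theta^j(g)$ coincide. Hence
$\theta^m(g)=hg$ for some $m\ge1$ and $h\in H$.

If $h\ne1$, the distinct invariant lifts $L_0$ and $h^{-1}L_0$ both
accumulate on $gL_0(0)$. This contradicts lemma~\ref{Lfree}. If $h=1$, then
$L_0$ and $gL_0$ are distinct lifts invariant under $F^m$, and $L_0$
accumulates on $gL_0(0)$, which is not fixed by $F^m$. This contradicts
lemma~\ref{Lfree} for $f^m$. \qed

\end{document}
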